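\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\til}{\widetilde}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Spectral gaps for Veech groups]{Spectral gaps for Veech groups in every genus: non-arithmetic lattices and Prym curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-arithmetic lattice Veech group in genus $g$ has bounded index in a lattice whose first Laplace eigenvalue is bounded below, both bounds depending only on $g$. For the Teichm\"uller curves in the Prym loci of $\cH(4)$ and $\cH(6)$ we bound the eigenvalue of the curve itself, so that the orbit graphs of square-tiled surfaces in these loci are expanders. We also show that in each genus a Hilbert modular surface carries boundedly many Teichm\"uller curves. The proofs rest on the bound $1/3$ for the second Lyapunov exponent of any rational orbit closure of rank two and dimension four.
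\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Laplace spectrum of Teichm\"uller curves. The group $G=\SL(2,\R)$ acts on each stratum of translation surfaces, and the stabilizer $\Gamma_X$ of a surface $X$ is its {\em Veech group}. When $\Gamma_X$ is a lattice, $\HH/\Gamma_X$ is called a {\em Teichm\"uller curve}. The lattice is arithmetic exactly when $X$ is affinely equivalent to a square-tiled surface \cite{GJ}. For a lattice $\Gamma$ we write $\lambda_1(\Gamma)$ for the bottom of the spectrum of the Laplacian of $\HH/\Gamma$, in curvature $-1$, on functions of mean zero.

Smillie and Weiss \cite{SW} proved that a stratum contains only finitely many Teichm\"uller curves with a cusp or a closed geodesic of bounded size. A bottleneck which is small only in comparison with the area is detected by $\lambda_1$. This leads to the question whether $\lambda_1(\Gamma_X)$ is bounded below in terms of the genus of $X$. Some restriction on $X$ is needed \cite{MWS}.

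For square-tiled surfaces in $\cH(2)$ a positive answer was conjectured by McMullen; see \cite{JM1,Tang}. Mukamel \cite{Muk} showed that the genera of the curves in $\cH(2)$ tend to infinity. Jeffreys and Matheus \cite{JM1,JM2,JM3} gathered further evidence, including diameter bounds in the Prym loci. In other directions, Avila and Gou\"ezel \cite{AG} obtained a gap for each single orbit closure, Magee \cite{Magee} for the congruence covers of a stratum, and Solan \cite{Solan} for the critical exponents of Veech groups which are not lattices. Our main result deals with the non-arithmetic lattices in all genera.

\begin{thm}\label{thm: main}
For every $g$ there are $c>0$ and $d$ with the following property. If $X$ has genus $g$ and $\Gamma_X$ is a non-arithmetic lattice, then $\Gamma_X$ has index at most $d$ in a lattice $\widehat\Gamma_X$ with $\lambda_1(\widehat\Gamma_X)\geq c$.
\end{thm}

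The index accounts for a possible failure of a Torelli theorem, and it disappears when such a theorem holds. Recall that the {\em Prym loci} in $\cH(4)$ and $\cH(6)$ consist of the surfaces with an involution whose anti-invariant holomorphic forms make up a two-dimensional space containing the given form \cite{McPrym}.

\begin{thm}\label{thm: prym}
There is $c>0$ such that $\lambda_1(\Gamma_X)\geq c$ for every lattice surface $X$, arithmetic or not, in the Prym loci of $\cH(4)$ and $\cH(6)$. In particular the Schreier graphs of the $\SL(2,\Z)$-orbits of square-tiled surfaces with period lattice $\Z^2$ in these loci form a family of expanders.
\end{thm}

The same proof applies to $\cH(2)$.

Suppose that a lattice surface $X$ has quadratic trace field. Let $T\subset H^1(X,\R)$ be spanned by the real and imaginary parts of its form, and let $T'$ be the Galois conjugate plane. The {\em type} of $X$ is the isomorphism class of the lattice $H^1(X,\Z)\cap(T\oplus T')$, together with its intersection form and the plane $T$. It specifies the Hilbert modular surface to which the curve maps.

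\begin{thm}\label{thm: count}
For every $g$ there is $d$ such that surfaces of genus $g$ and of any given type generate at most $d$ Teichm\"uller curves.
\end{thm}

In $\cH(2)$ and the Prym loci the exact number is known \cite{McSpin,LN1,LN2}. Theorem \ref{thm: count} also covers, for example, the gothic curves of \cite{MMW}. From Theorem \ref{thm: main} we obtain:

\begin{cor}\label{cor: gonality}
For every $g$ there is $c>0$ such that a non-arithmetic Teichm\"uller curve of area $a$, generated by a surface of genus $g$, has gonality at least $ca$.
\end{cor}

One of our counting arguments resembles the device behind the finiteness results of \cite{SW}: a coincidence between flat surfaces is recorded by an integer matrix, there are few matrices of a given size, and the matrix leaves only finitely many possibilities for the surface. We count surfaces with the same periods, and keep track of the rate of growth (Lemma \ref{lem: count}). The matrices which occur along a typical geodesic turn out to grow slowly, so there are far fewer matrices than geodesics. We use this shortage twice. It forces the correlations of an almost invariant function, between surfaces with the same periods, to be locally constant. It then puts all such correlations, except the trivial ones, in conflict with Selberg's $3/16$ bound on a Hilbert modular surface.

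We do not know whether one can always take $d=1$ in Theorem \ref{thm: main}. We say nothing about arithmetic curves outside the loci of \S\ref{sec: loci}, and our constants are ineffective.

\section{Basics}

We fix notation and state the results which we take from the literature. All surfaces have area one. We put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_v=\begin{pmatrix}1&v\\0&1\end{pmatrix},
\]
and we let $A_t$ be the operator of averaging over $\SO(2)g_t\SO(2)$.

\subsection{Orbit closures}\label{sec: loci}
By \cite{EM,EMM}, a closed $G$-invariant subset of a stratum is a finite union of affine invariant submanifolds. There are countably many of these, and their affine measures are all the ergodic invariant probability measures. We call such a submanifold $M$ a {\em basic locus} if its real tangent bundle $E\subset H^1(X,\Sigma;\R)$, including the scaling direction, has dimension four, is defined over $\Q$, and injects into absolute cohomology. The Prym loci and $\cH(2)$ are basic.

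\begin{prop}[{\cite[Theorem 1.5]{EFW}}]\label{prop: EFW}
In each genus, finitely many basic loci contain all but finitely many of the closed orbits with non-arithmetic Veech group.
\end{prop}

From now on $M$ is a basic locus and $\mu$ is its affine probability measure. The image in absolute cohomology of the tangent space of an orbit closure is symplectic \cite{AEM}. Thus $E$ is symplectic, and every proper closed invariant subset of $M$ is a finite union of closed orbits. We delete the finitely many closed orbits which make up the self-intersections and the orbifold singularities. Then $M$ is a connected manifold and $E$ is a flat bundle on it, with a flat lattice $E_\Z$ coming from absolute cohomology.

\begin{lem}\label{lem: equi}
Let $\sigma_n$ be probability measures on $M$ with $\|g_*\sigma_n-\sigma_n\|\to0$ in total variation for all $g\in G$. Suppose that each closed orbit is $\sigma_n$-null for large $n$. Then $\sigma_n\to\mu$.
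\end{lem}

\begin{proof}
Let $N$ be a closed orbit or the empty set. By \cite[Proposition 2.13]{EMM} and Jensen's inequality there are $t,r_0,C$ and a function $u=\log f_N\geq0$ on the complement of $N$ in the stratum with the following properties. Its sublevel sets are relatively compact in this complement, it changes by at most $C$ under elements of $\SO(2)g_t\SO(2)$, and $A_tu\leq u-1$ where $u\geq r_0$.

For $r\geq r_0$ let $u_r=\max(u,r)$. The function $u_r(X)-u_r(gX)$ is bounded and changes sign under $(X,g)\mapsto(gX,g^{-1})$. Hence $\int(u_r-A_tu_r)\,d\sigma_n\to0$, which gives
\[
\sigma_n\{u>r+C\}\leq C\,\sigma_n\{|u-r|\leq C\}+o(1).
\]
Averaging over $J$ values of $r$ spaced $3C$ apart, we find a number $R$ with $\limsup\sigma_n\{u>R\}\leq C/J$. So every limit of $\sigma_n$ is an invariant probability measure which gives no mass to closed orbits. It must be $\mu$.
\end{proof}

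\subsection{Periods and Hodge norms}
Let $\til M\to M$ be the smallest connected cover on which $E$ is trivial. Its deck group is the monodromy group $\Lambda\subset\Sp(E_\Z)$. The real and imaginary parts of the form define the {\em period map}
\[
\per:\til M\to\{\omega=(x,y)\in E^2:\langle x,y\rangle=1\}.
\]
It is a $G$-equivariant local diffeomorphism, and it identifies $\mu$ locally with an $\Sp(E)$-invariant volume. We write $T=T(X)$ for the span of $x,y$, and $V$ for its symplectic complement in $E$. Both are constant on $G$-orbits in $\til M$.

Let $\HH(V)$ be the hyperbolic plane of unimodular Euclidean norms on $V$. We take the distance between two norms to be the logarithm of their largest ratio, so that a ball of radius $r$ has area $O(e^{2r})$. A boundary point is identified with the line in $V$ which is contracted as it is approached. We will use the following facts.

\begin{itemize}
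\item[(F1)] The quotient $\mathbb PM=M/\SO(2)$ is an algebraic variety and $E$ is a Hodge substructure. Let $F$ be the two-dimensional space of holomorphic forms with absolute class in $E\otimes\C$. Then the relative classes of these forms also lie in $E\otimes\C$ \cite{Fi1}.

\item[(F2)] Let $\phi(X)\in\HH(V)$ be the Hodge norm. Along each Teichm\"uller disk, $\phi$ is holomorphic and $d(\phi(X),\phi(g_tX))\leq|t|$. The derivative of the Hodge structure along the disk is a multiple of the symmetric form $\beta(\alpha,\alpha')=\frac i2\int\alpha\alpha'\bar\omega/\omega$ on $F$. If $\omega,\omega_2$ is an orthonormal basis of $F$, then $\beta(\omega,\omega)=1$, $\beta(\omega,\omega_2)=0$ and $|\beta(\omega_2,\omega_2)|<1$ \cite{Forni}.

\item[(F3)] For every ergodic $G$-invariant probability measure, the Lyapunov exponent $\lim_{t\to\infty} d(\phi(X),\phi(g_tX))/t$ is the integral of $|\beta(\omega_2,\omega_2)|^2$ \cite{Forni,EKZ}. Its value $\chi$ for $\mu$ is positive \cite{Fi2}.

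\item[(F4)] For almost every $X$, the component through $X$ of the subset of $\til M$ on which $y$ is constant is mapped homeomorphically by $\per$ onto $\{x:\langle x,y\rangle=1\}$. This follows from \cite[Theorem 1.2]{MW}, since the horizontal foliation is almost surely uniquely ergodic and without saddle connections \cite{KMS}.
\end{itemize}

The space of {\em isoperiodic pairs} is
\[
P=\Lambda\backslash\{(X,X')\in\til M^2:\per X=\per X'\}.
\]
Both projections to $M$ are local diffeomorphisms, and they pull $\mu$ back to the same $G$-invariant measure $\mu_P$.

\begin{lem}\label{lem: count}
Let $K\subset M$ be compact. For any $\omega$, any $q\in\HH(V)$ and any $r\geq0$, at most $C_Ke^{2r}$ points $X\in\til M$ over $K$ satisfy $\per X=\omega$ and $d(\phi(X),q)\leq r$. The pairs over $K$ with $d(\phi(X),\phi(X'))\leq r$ form a compact subset of $P$, of measure at most $C_Ke^{2r}$.
\end{lem}

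\begin{proof}
Choose a compact $\til K\subset\til M$ which maps onto $K$, and write $X=\gamma X_0$ with $\gamma\in\Lambda$ and $X_0\in\til K$. If $\gamma$ and $\gamma'$ both occur, then $\gamma^{-1}\gamma'$ is an integer matrix of norm $O(e^{2r})$. Given $\gamma$ there are boundedly many $X_0$, because $\per$ is locally injective. This proves compactness, and the bound for $r\leq1$. In general we cover the ball by $O(e^{2r})$ unit balls.
\end{proof}

\subsection{Special planes and twins}
If $X$ has a closed orbit, then $T$ is rational, or else it is defined over a real quadratic field and its conjugate is $V$. Indeed $T$ is an eigenspace of $\gamma+\gamma^{-1}$, where $\gamma\in\Lambda$ comes from a hyperbolic element of $\Gamma_X$. We call such planes {\em special}. Since $\gamma+\gamma^{-1}$ is integral, $\Lambda T$ is closed and discrete among symplectic planes. Therefore
\[
\cC_T=\Lambda\backslash\{X\in\til M:T(X)\in\Lambda T\}
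\]
is a finite union of closed orbits. We give it the measure $m_T$ induced by a fixed Haar measure on $G$.

Two isoperiodic points $X,X'\in\til M$ are {\em twins} if $\phi(gX)=\phi(gX')$ for all $g\in G$. This is an equivalence relation, and we let $k_0$ be its indicator function on $P$. The condition is real analytic, so up to a null set the twins form a union of components of $P$.

\subsection{Spectral bounds}
The stabilizer of $T$ in $\Sp(E)$ is $H=\SL(T)\times\SL(V)$. If $T$ is special then $H$ is defined over $\Q$, and its rational points form $\SL(2,\Q)^2$ or $\SL(2)$ of a real quadratic field.

\begin{prop}\label{prop: spectral}
\begin{itemize}
\item[(i)] {\rm \cite{Sel,GeJ}} If $T$ is special and $S\subset H$ is a congruence subgroup, then each of the two partial Laplacians of $S\backslash(\HH\times\HH)$ has spectrum in $\{0\}\cup[3/16,\infty)$.
\item[(ii)] {\rm \cite{Oh}} In a unitary representation of $\Sp(E)$ without invariant vectors, the matrix coefficients of smooth vectors on $\SO(2)g_t\SO(2)\subset\SL(T)$ are at most $e^{-t/2+o(t)}$.
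\end{itemize}
\end{prop}

We will use both through the estimate
\begin{equation}\label{eq: decay}
\|A_tv\|\leq e^{-t/2+o(t)}.
\end{equation}
It holds for the vectors in (ii), as one sees by expanding $\langle A_t^2v,v\rangle$. It also holds in any unitary representation of $G$ whose Laplace spectrum on $\SO(2)$-invariant vectors lies in $[3/16,\infty)$.

\section{Slow growth of Hodge norms}

\begin{prop}\label{prop: third}
Every basic locus has $\chi\leq1/3$.
\end{prop}

\begin{proof}
Pass to a finite cover on which the zeros are labelled and $E_\Z$ has a level structure. For a zero $z$ of $\omega$, let $m$ be its order, and let $\ell\leq m$ be the least order at $z$ of a form in $F$, for generic $X$. We claim that
\begin{equation}\label{eq: orders}
m\geq3\ell+2\quad\text{for some zero }z.
\end{equation}

Suppose not. By (F1) the relative class of $\omega_2$ is tangent to the locus. The corresponding deformation replaces $\omega$ by $\omega+t\omega_2$ outside small disks around the zeros, and glues the disks back so as to match the flat coordinates. Its Kodaira--Spencer class is therefore given by the vector fields $(\int_z\omega_2)/\omega$ on annuli around the zeros. So the derivative of the Hodge structure of $E$ in this direction is a multiple of
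\[
(\alpha,\alpha')\mapsto\sum_z\operatorname{Res}_z\Big(\frac{\alpha\alpha'}{\omega}\int_z\omega_2\Big),\qquad\alpha,\alpha'\in F.
\]
The differential in parentheses has order at least $3\ell+1-m\geq0$, so this derivative vanishes.

Hence the algebraic map from the threefold $\mathbb PM$ to the moduli space of abelian surfaces has image of dimension at most two, and the class $[\omega]\in\mathbb P(F)$ is not constant on a generic fiber. Fix such a fiber, over a smooth point of the closure of the image. All but finitely many points of $\mathbb P(F)$ occur on it. Moreover there is a nonzero $\theta\in\operatorname{Sym}^2F$ which annihilates the tangent space of the image.

Choose an orthonormal basis $\alpha,\alpha'$ of $F$ such that both $[\alpha]$ and $[\alpha']$ occur, and write $\theta=a\alpha^2+b\alpha\alpha'+c\alpha'^2$. By (F2) at the point $[\alpha]$, either $|a|<|c|$ or $a=c=0$. At the point $[\alpha']$ we get the same alternative with $a$ and $c$ exchanged. So $a=c=0$ for almost every orthonormal basis, whence $\theta=0$. This contradiction proves \eqref{eq: orders}.

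We finish with a degree comparison as in \cite{YZ}. Consider a Teichm\"uller curve in $M$ on which $\ell$ takes its generic value. After a base change it carries a stable family in which $z$ is a section avoiding the nodes, and $\omega$ vanishes there to order exactly $m$, also over the cusps. Let $\mathcal N$ be the conormal bundle of the section, and let $\mathcal L_1,\mathcal L_2$ be the Hodge line bundles of $T$ and $V$. Leading Taylor coefficients give an isomorphism $\mathcal L_1\to\mathcal N^{m+1}$ and a nonzero map $\mathcal L_2\to\mathcal N^{\ell+1}$. By \cite{BM} the exponent of the curve is
\[
\frac{\deg\mathcal L_2}{\deg\mathcal L_1}\leq\frac{\ell+1}{m+1}\leq\frac13 .
\]
There are infinitely many such curves, since square-tiled surfaces are dense in $M$. They equidistribute by Lemma \ref{lem: equi}, and the integrand in (F3) is bounded and continuous. So $\chi\leq1/3$.
\end{proof}

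Consider the spaces
\[
\cB=\Lambda\backslash\{(X,q):q\in\HH(V)\},\qquad
Z=\Lambda\backslash\{(\omega,q):q\in\HH(V)\},
\]
with their product measures. The group $G$ acts on them, leaving $q$ fixed. The period map induces an equivariant map $\pi:\cB\to Z$ which preserves measure locally, and we write $\pi_*$ for summation over its fibers. Note that $Z=\Lambda\backslash\Sp(E)/\SO(V)$, with $G$ acting on the right as $\SL(T)$.

\begin{prop}\label{prop: slow}
If $\psi\in C_c(\cB)$ is non-negative and nonzero, then $\|A_t\psi\|_2\geq e^{-t/3-o(t)}$.
\end{prop}

\begin{proof}
Let $\eps>0$. For large $t$, half of the integral of $A_t\psi$ comes from the set where $d(\phi(X),q)\leq(\chi+\eps)t$. This set has measure $O(e^{2(\chi+\eps)t})$. Now apply the Cauchy--Schwarz inequality and Proposition \ref{prop: third}.
\end{proof}

\begin{cor}\label{cor: congruence}
The group $\Lambda$ is a congruence subgroup of $\Sp(E_\Z)$.
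\end{cor}

\begin{proof}
For smooth $\psi$ as above, positivity gives $\|A_t\pi_*\psi\|_2\geq\|A_t\psi\|_2$, so \eqref{eq: decay} fails for $\pi_*\psi$. Thus $L^2(\Lambda\backslash\Sp(E))$ has an invariant vector, and $\Lambda$ has finite index in $\Sp(E_\Z)$. It is a congruence subgroup by \cite{BMS}.
\end{proof}

\section{Invariant kernels}

In this section we describe the possible correlations between isoperiodic surfaces. We need the following statement, whose proof is given in the appendix.

\begin{prop}\label{prop: locally constant}
Every measurable $G$-invariant function on $P$ agrees almost everywhere with a locally constant function.
\end{prop}

A {\em kernel} is a locally constant function $k:P\to\R$ which is symmetric and positive semidefinite on each fiber of $\per$, and which equals $1$ on the components consisting of twins. On each fiber we can then write $k(X,X')=\langle v_X,v_{X'}\rangle$, for unit vectors $v_X$ in a Hilbert space.

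\begin{thm}\label{thm: dichotomy}
Let $k$ be a kernel. Either $k\equiv1$, or there is $\delta>0$ such that $k-\delta k_0$ is positive semidefinite on almost every fiber.
\end{thm}

For $\eta\in V(X)$, an {\em $\eta$-loop} from $X$ to $X^*$ is a path in $\til M$ with periods $\omega+\zeta(\tau)\eta$. Here we view $\omega$ as $x+iy$, and $\zeta$ is a loop in $\C$ based at $0$. The points $X$ and $X^*$ are isoperiodic. The theorem follows from the next two lemmas.

\begin{lem}\label{lem: moves}
Suppose $k(X,X^*)=\kappa<1$ for some $\eta$-loop. Then the second alternative holds with $\delta=(1-\kappa)/2$.
\end{lem}

\begin{proof}
Since $\chi>0$, the limits $\xi^\pm(X)=\lim_{t\to\pm\infty}\phi(g_tX)$ exist in $\partial\HH(V)$ and are distinct, for almost every $X$. They are radial limits of the holomorphic maps in (F2), and this has two consequences. By the Riesz uniqueness theorem, $\xi^+(X)\neq\xi^+(X')$ for almost every pair which is not a pair of twins. By L\"owner's lemma, as $X$ is rotated, $\xi^-(X)$ is distributed according to the visual measure from $\phi(X)$.

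Normalize the given $\eta$ to have Hodge norm one. The same loop $\zeta$ lifts for all nearby $(X,\eta)$, and its endpoint does not change when $\eta$ alone is moved slightly. We may also rotate $X$ and $\zeta$ together. So there are $\delta_0>0$ and a set $U\subset M$ of positive measure with the following property. For $X$ over $U$ there is $X^*$ with $k(X,X^*)=\kappa$, which can be reached by an $\eta$-loop with $|\zeta|$ uniformly bounded, for every unit vector $\eta$ making an angle less than $\delta_0$ with $\xi^-(X)$.

We claim that the following holds in almost every fiber. Given $X$ and finitely many $X_1,\dots,X_r$ which are not twins of $X$, there is $X^*$ in the fiber with
\begin{equation}\label{eq: move}
k(X,X^*)=\kappa,\qquad k(X^*,X_i)=k(X,X_i)\quad(1\leq i\leq r).
\end{equation}
Choose a compact $K$ with $r\mu(M\smallsetminus K)<\mu(U)$. By the ergodic theorem there are arbitrarily large $t$ with $g_tX$ over $U$ and all $g_tX_i$ over $K$. Let $\eta_i$ be a unit vector for $\phi(g_tX)$ which is shortest for $\phi(g_tX_i)$. Since $\xi^+(X)$ differs from $\xi^+(X_i)$ and from $\xi^-(X)$, the length of $\eta_i$ for $\phi(g_tX_i)$ tends to zero. So does its angle with $\xi^-(X)$, measured by $\phi(g_tX)$.

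Thus for large $t$ there is an $\eta_i$-loop from $g_tX$ to $(g_tX)^*$. The same loop of periods lifts to a closed loop at $g_tX_i$, since it stays in a period chart there. As $k$ is locally constant, \eqref{eq: move} holds with $X^*=g_{-t}(g_tX)^*$.

Now let $X_1,\dots,X_r$ be points of the fiber, no two of which are twins. We choose $X_j^*$ successively, applying the claim to $X_j$ and to the points $X_i$ $(i\neq j)$ and $X_i^*$ $(i<j)$. This is allowed: if $X_i^*$ were a twin of $X_j$, then \eqref{eq: move} would give $v_{X_i^*}=v_{X_j}=v_{X_i}$, contrary to $\kappa<1$. The vectors $w_j=v_{X_j}-v_{X_j^*}$ are pairwise orthogonal, of squared norm $2(1-\kappa)$, and $\langle w_j,v_{X_i}\rangle$ is $1-\kappa$ for $i=j$ and zero otherwise. Bessel's inequality gives $\|\sum c_iv_{X_i}\|^2\geq\delta\sum c_i^2$. Since twins have the same vector, this is the assertion.
\end{proof}

\begin{lem}\label{lem: steinberg}
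Suppose $k(X,X^*)=1$ for every $\eta$-loop. Then $k\equiv1$.
\end{lem}

\begin{proof}
Let $\widehat M$ be the connected manifold of points $X\in\til M$ together with a symplectic basis $\eta,\eta'$ of $V$. It maps by a local diffeomorphism to the space of symplectic frames $(x,y,\eta,\eta')$ of $E$, on which $\Sp(4,\R)$ acts simply transitively by change of basis. The action of the block diagonal subgroup $G\times G$ lifts to $\widehat M$. Write $z\sim z'$ if $z,z'\in\widehat M$ have the same frame and $k=1$ on the underlying pair. This is an equivalence relation. It is preserved when one path of frames is lifted from both points.

The four long root groups lie in $G\times G$. Up to conjugation by $G\times G$, a short root group keeps $y$ fixed, so by (F4) its flow lifts almost everywhere. Thus the free product of the eight root groups acts on $\widehat M$, by measure-preserving maps defined almost everywhere. The words $w$ with $wz\sim z$ for almost every $z$ form a normal subgroup $\mathcal R$.

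Let $N_1$ and $N_2$ be the unipotent radicals of the stabilizers of the lines of $y$ and $\eta$. They are Heisenberg groups. A loop in $N_1$ lifts to a closed loop from almost every point, by (F4). A lift of a loop in $N_2$ is an $\eta$-loop, so its ends are equivalent. The same holds for the conjugates of these groups by $G\times G$.

We check that $\mathcal R$ contains the Steinberg commutator relations. For two long roots they hold in $G\times G$. Two distinct short roots which are not opposite generate one of the Heisenberg groups above, and their relation is a loop in that group. Finally let $a$ be long and $b$ short. Conjugation by an element of the root group of $a$ takes the lifted flow of $b$ to the lifted flow of the conjugate one-parameter group. If $a+b$ is not a root this is the same flow. Otherwise it lies in the Heisenberg group generated by $b$ and $a+b$, and the relation is again a loop in that group.

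The commutator relations, together with the relations which hold in the $\SL(2,\R)$ of a long root, present $\Sp(4,\R)$ \cite{St,Mat}. So $\mathcal R$ contains every word which is trivial in $\Sp(4,\R)$.

Let $X,X'$ be isoperiodic, and give them the same frame. The root groups generate $\Sp(4,\R)$ locally, so the two points of $\widehat M$ are joined by a path made of lifted root segments. The corresponding word is trivial in $\Sp(4,\R)$, and the path lifts from all nearby points. Hence $k=1$ almost everywhere near $(X,X')$, and so $k(X,X')=1$.
\end{proof}

\section{Finiteness of curves with a small gap}

We now prove a more precise statement, from which the theorems of the introduction will follow.

\begin{thm}\label{thm: precise}
Let $M$ be a basic locus. There is $c>0$ such that the following holds for all but finitely many $\Lambda$-orbits of special planes $T$. If $f\in L^2(\cC_T)$ is $\SO(2)$-invariant, has mean zero, and takes equal values at twins, then $\|\nabla f\|_2^2\geq c\|f\|_2^2$.
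\end{thm}

\begin{proof}
Otherwise there are inequivalent planes $T_n$ and real functions $f_n$ of this kind with $\|f_n\|_2=1$ and $\|\nabla f_n\|_2\to0$. Then $\|gf_n-f_n\|_2\to0$ locally uniformly in $g\in G$. Write $\cC_n$ and $m_n$ for $\cC_{T_n}$ and $m_{T_n}$. By Lemma \ref{lem: equi},
\begin{equation}\label{eq: limits}
f_n^2\,m_n\to\mu,\qquad m_n/m_n(\cC_n)\to\mu .
\end{equation}

Consider the signed measures $f_n(X)f_n(X')\,dm_n(X)$ on $P$. By \eqref{eq: limits} and the Cauchy--Schwarz inequality in charts, a subsequence converges on compact sets to $k\mu_P$, with $|k|\leq1$. The function $k$ is $G$-invariant, so by Proposition \ref{prop: locally constant} we may take it to be locally constant. It is a kernel. Indeed, positivity passes to the limit when finitely many isoperiodic points are continued over a small set of periods, and $k=1$ on twins by \eqref{eq: limits}.

Let $Y_n\subset Z$ be the set of points whose plane lies in $\Lambda T_n$, with the measure induced by Haar measure and hyperbolic area. By Corollary \ref{cor: congruence}, $Y_n/\SO(2)$ is a congruence quotient of $\HH\times\HH$. For real $\psi\in C_c(\cB)$ define
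\[
F_n^\psi=\pi_*(f_n\psi)\in L^2(Y_n).
\]
By Lemma \ref{lem: count} the sums defining $F_n^\psi$ have boundedly many terms, so $\|gF_n^\psi-F_n^{g\psi}\|_2\to0$. Unfolding, we get
\[
\|F_n^\psi\|_2^2\to Q(\psi):=\int_Pk(X,X')\int_{\HH(V)}\psi(X,q)\psi(X',q)\,dq\,d\mu_P ,
\]
since the inner integral is continuous and compactly supported on $P$. So the representation of $G$ on the completion for $Q$ is weakly contained in $\bigoplus L^2(Y_n)$. By Proposition \ref{prop: spectral}(i), its Laplace spectrum lies in $\{0\}\cup[3/16,\infty)$. We consider the two alternatives of Theorem \ref{thm: dichotomy}.

{\em Suppose $k-\delta k_0$ is positive semidefinite.} Then $Q\geq\delta Q_0$, where $Q_0$ is defined using $k_0$. Hence the representation given by $Q_0$ is contained in the one given by $Q$.

It has no invariant vectors. To see this, note that twins have the same Hodge norm. By Lemma \ref{lem: count}, a matrix coefficient $Q_0(g_t\psi,\psi')$ is therefore bounded in absolute value by
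\[
C\mu\{X:d(\phi(X),\phi(g_tX))\leq C\},
\]
and this tends to zero because $\chi>0$. So \eqref{eq: decay} holds for $Q_0$. But $Q_0(A_t\psi)\geq\|A_t\psi\|_2^2$ for $\psi\geq0$, and this contradicts Proposition \ref{prop: slow}.

{\em Suppose $k\equiv1$.} Then $Q(\psi)=\|\pi_*\psi\|_{L^2(Z)}^2$. The image of $\pi$ is open and is a union of $H$-orbits, so it has full measure by Moore's ergodicity theorem. Given $\eps>0$, we can thus choose $\psi$ so that $\pi_*\psi$ has norm one and is within $\eps$ of a constant in $L^2(Z)$. It is then moved by at most $2\eps$ by $A_1$, and also by averaging over unit circles in the variable $q$. The same holds for $F_n^\psi$, up to $o(1)$. By Proposition \ref{prop: spectral}(i), $F_n^\psi$ is within $O(\eps)$ of a constant.

On the other hand, the projection of $F_n^\psi$ to the constants has norm
\begin{equation}\label{eq: mean}
\operatorname{vol}(Y_n)^{-1/2}\,\Big|\int f_n\bar\psi\,dm_n\Big|,\qquad\text{where }\ \bar\psi(X)=\int\psi(X,q)\,dq .
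\end{equation}
Lemma \ref{lem: count} and \eqref{eq: limits} give $\operatorname{vol}(Y_n)\geq c'm_n(\cC_n)$ for some $c'>0$. The signed measures $m_n(\cC_n)^{-1/2}f_nm_n$ have total mass zero. By \eqref{eq: limits} they are tight, and any limit has a bounded invariant density with respect to $\mu$. By ergodicity they tend to zero. So \eqref{eq: mean} tends to zero, which is a contradiction when $\eps$ is small.
\end{proof}

\section{Consequences for Veech groups}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: count}]
Every lattice has $\lambda_1>0$, so we may discard finitely many curves. By Proposition \ref{prop: EFW} we may then work in one basic locus, with a plane $T$ for which Theorem \ref{thm: precise} holds.

Any two orbits in $\cC_T$ contain a pair of twins, since otherwise a locally constant function would violate Theorem \ref{thm: precise}. Hence all points over $\cC_T$ have the same number $d_T$ of twins. Fix a compact $K$ whose interior has measure more than $1/2$. By Lemma \ref{lem: equi} we may assume $m_T(K)\geq m_T(\cC_T)/2$. Integrating over the pairs of twins whose first member lies over $K$, and using Lemma \ref{lem: count}, we get
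\[
d_T\,m_T(K)\leq C_K\,m_T(\cC_T).
\]
So $d_T\leq2C_K$. In particular $\cC_T$ consists of at most $2C_K$ orbits. The planes of a given type fall into at most $[\Sp(E_\Z):\Lambda]$ orbits of $\Lambda$, and Theorem \ref{thm: count} follows.

Let $\widehat\Gamma_X$ be the group of $g\in G$ such that $gX$ is $\Lambda$-equivalent to a twin of $X$. It contains $\Gamma_X$ with index at most $d_T$, and $G/\widehat\Gamma_X$ is the quotient of $\cC_T$ by the twin relation. Thus Theorem \ref{thm: precise} gives $\lambda_1(\widehat\Gamma_X)\geq c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: gonality}]
The gonality of $\HH/\Gamma_X$ is at least that of its quotient $\HH/\widehat\Gamma_X$. By the Li--Yau inequality, in the form used in \cite{Abr}, the latter is at least $\lambda_1(\widehat\Gamma_X)\operatorname{area}(\HH/\widehat\Gamma_X)/8\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: prym}]
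By Theorem \ref{thm: precise} it suffices to show that twins $X,X'$ are isomorphic translation surfaces. The statement about graphs then follows from the Brooks--Burger comparison; see \cite{EHK}.

Twins determine the same abelian surface $F^*/E_\Z^*$ and the same form $\omega$ on it. Map $X$ and $X'$ to this surface by integration from their zeros, which have order $m\in\{4,6\}$, and let $D,D'$ be the images. Both maps are birational onto their images. Indeed the normalization of $D$ has genus at least two, so $\omega$ has a zero on it, of some order $m'\geq1$. The degree of the map times $m'+1$ is then the prime $m+1$.

The homology class of each image is the intersection form of $E_\Z$, which has type $(1,2)$ if $m=4$ and $(2,2)$ if $m=6$. So $D\cdot D'$ is $4$ or $8$ respectively.

Suppose $D\neq D'$. Each has a branch at the origin on which the linear coordinate $\int\omega$ vanishes to order $m+1$. These branches meet with multiplicity at least $m+1$, which is a contradiction for $m=4$.

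For $m=6$, the surface $X$ is topologically obtained by gluing two copies of its quotient along a slit joining the two branch points. The two lifts of the slit form a separating curve, so anti-invariant forms have zero integral along the slit. Hence the second fixed point of the involution also maps to the origin. Both curves thus have a second branch there, and $D\cdot D'\geq7+3>8$.

So $D=D'$, and $X$ is isomorphic to $X'$. In $\cH(2)$ the corresponding comparison is $3>2$.
\end{proof}

\appendix

\section{Invariant sets of isoperiodic pairs}

We prove Proposition \ref{prop: locally constant} by a variant of Hopf's argument, adapted to the fact that $P$ may have infinite measure. An invariant set which is not locally trivial produces functions of high frequency transverse to the orbits. Such functions spread out at the maximal rate $e^{2t}$, a phenomenon related to the bound on the essential spectrum in \cite{AG}. But by Lemma \ref{lem: count} the available measure is only about $e^{4\chi t}$.

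\begin{proof}[Proof of Proposition \ref{prop: locally constant}]
Suppose $\mathcal A\subset P$ is invariant and its indicator is not almost everywhere locally constant. Let $\eps=1/100$. We will choose a large integer $N$ and then let an integer $s$ tend to infinity. Multiplicative constants may depend on $N$ but not on $s$. Constants in exponents, as in $e^{O(s)}$, are absolute.

{\em Step 1: two trajectories.} Add a symplectic basis $\eta,\eta'$ of $V$ to each pair, as in Lemma \ref{lem: steinberg}. The indicator of $\mathcal A$ is invariant under $G\times G$. If it were also invariant under the local root flow $y\mapsto y+\tau\eta$, it would be annihilated by the whole Lie algebra of $\Sp(4,\R)$, and so would be locally constant. Hence there are random points $p\in\mathcal A$ and $p'\notin\mathcal A$, joined by a short segment of this flow, whose laws are bounded by a multiple of $\mu_P$ and supported in a compact set $\Omega$.

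Call a segment $g_\tau p$, $0\leq\tau\leq s$, {\em regular} if between any times $\tau$ and $\tau'$ each of its two Hodge norms changes by a factor at most $e^{\chi|\tau-\tau'|+\eps s}$. Applying (F3) at multiples of $\eps s/8$, and (F2) in between, we see that this has probability tending to one. So there is a compact $K$ such that for large $s$ the following event $\mathcal S$ has probability at least $1/2$: for $0\leq j\leq N$, the pairs $g_{js}p$ and $g_{js}p'$ lie over $K$ and begin regular segments.

For a pair $p$, let $\|\cdot\|_p^2$ be the sum of the squares of its two Hodge norms on $V$. On $\mathcal S$ the displacement between $g_{js}p$ and $g_{js}p'$ is $O(e^{-js/2})$ in this norm.

{\em Step 2: a transversal.} For small $a\in V^2$ let $p(a)$ be the pair near $p$ with periods proportional to $\omega+a$. For $p$ over $K$, the maps $(g,a)\mapsto gp(a)$ are charts of uniform size and bounded distortion, when $a$ is measured by $\|\cdot\|_p$. In these charts $\mu_P$ is the product of Haar measure with a holonomy invariant transverse measure, which is comparable to a constant multiple $c_p\,da$ of Lebesgue measure.

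Fix small symmetric neighborhoods $B_0\Subset B$ of the identity in $G$, and let $\rho=e^{-C_1s}$, with $C_1$ large. By a Vitali argument there are pairs $p_i$ over $K$ such that the boxes $B_0\{p_i(a):\|a\|<\rho\}$ cover the pairs over $K$, while the boxes $BD_i$ have bounded overlap, where $D_i=\{p_i(a):\|a\|<3\rho\}$. Let $\cT=\bigsqcup D_i$, with the measures $c_{p_i}da$. A unit ball in a $G$-orbit meets $\cT$ boundedly many times.

Let $j_0$ be a sufficiently large absolute constant. On $\mathcal S$, for $j_0\leq j\leq N$, choose points $a_j,a_j'$ in a common $D_i$, of norm less than $2\rho$, with
\begin{equation}\label{eq: coupling}
g_{js}p\in Ba_j,\qquad g_{js}p'\in Ba_j',\qquad\|a_j-a_j'\|=O(e^{-js/2}).
\end{equation}
Let $f_j,f_j'$ be the densities of their laws restricted to $\mathcal S$. They are bounded, and they are supported in $\mathcal A$ and in its complement respectively.

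{\em Step 3: a transfer operator.} An {\em arrow} from $a\in\cT$ to $b\in\cT$, both of norm less than $2\rho$, is an element $g=h'g_sh$ with $h,h'\in B$ and $ga=b$, such that the segment $g_\tau ha$ is regular. If $C_1$ is large, holonomy along an arrow from $D_i$ to $D_{i'}$ extends to a map $\Phi$ from $D_i$ into the chart of $p_{i'}$. We call this extension a {\em branch}. It is fractional linear in the natural coordinates on the Grassmannian of planes, and its derivatives of bounded order, and those of its inverse, are $e^{O(s)}$. Each disk is the source or target of $e^{O(s)}$ branches.

Take standard cutoffs $\vartheta_i$, supported in $D_i$ and equal to $1$ for $\|a\|\leq2\rho$, and set
\[
Lf=\sum_\Phi\vartheta_{i'}\cdot(\vartheta_if)\circ\Phi^{-1}.
\]
This positive operator preserves the property of being supported in $\mathcal A$, or in its complement. We claim that after shrinking $\mathcal S$ to an event of probability at least $1/4$,
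\begin{equation}\label{eq: transfer}
f_{j+1}\leq Ce^{-2s}Lf_j,\qquad f'_{j+1}\leq Ce^{-2s}Lf'_j .
\end{equation}

Let $\nu_j(a)$ be the Haar measure of the set of $h\in u_{[0,1]}B$ with $g_{-js}ha\in u_{[0,1]}\Omega$. By bounded overlap, $\int_\cT\nu_j\leq C$. An arrow $g$ from $a$ to $b$ contributes to $f_{j+1}(b)$ at most a constant times the Haar measure of
\[
\{h\in B:g_{-js}ha\in\Omega,\ g_sh\in Bg\}.
\]
The translates of this set by $u_v$, with $v\in[0,1]$ a multiple of $Ce^{-2s}$, are disjoint, and they lie in the set defining $\nu_j(a)$. So the contribution is at most $Ce^{-2s}\nu_j(a)$.

It remains to arrange that $f_j\geq c\nu_j$ wherever $f_j>0$, and likewise for $f_j'$. Remove from $\mathcal S$ the outcomes for which some $a_j$ or $a_j'$ violates this inequality, recompute the densities, and repeat countably often. Each point of $\cT$ causes a removal at most once for each density. So the total probability lost is at most $2c\sum_j\int\nu_j$, which is less than $1/4$ for small $c$. This proves \eqref{eq: transfer}.

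{\em Step 4: high frequencies.} For $u\in L^2(\cT)$ take the Fourier transform in each chart, and let $u^{\rm low}$ be the part with frequencies at most $\Theta=e^{C_2s}$. We claim that if $C_2$ is large, then
\begin{equation}\label{eq: high}
\|Lu\|_2\leq e^{(1+7\eps)s}\|u\|_2+e^{O(s)}\|u^{\rm low}\|_2 .
\end{equation}

Write the element $h$ of an arrow as $bu_v$ with $b$ lower triangular. We sort the branches leaving $D_i$ into $O(e^{2s})$ {\em forward classes}, by specifying $v$ to within a small multiple of $e^{-2s}$. Segments in one class stay uniformly close for $0\leq\tau\leq s$. At each point, boundedly many branches of each class contribute to $L$. We define the {\em backward classes} at $D_{i'}$ by reversing time. In each class fix one regular segment.

Along a segment, a transverse covector $\xi=(\xi_1,\xi_2)\in(V^*)^2$ becomes $(e^{-\tau}\xi_1,e^\tau\xi_2)$. Let $R(\tau)$ be the ratio of the norm of its second component to that of its first, at time $\tau$. By regularity,
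\begin{equation}\label{eq: ratio}
R(\tau)\leq e^{-(\tau'-\tau)+2\eps s}R(\tau')\qquad(\tau\leq\tau').
\end{equation}
For an integer $0\leq l<s$, let $W_l(A)$ be the cone of covectors with $R(l)\leq A$ and $R(l+1)\geq1/A$. We omit the first condition if $l=0$ and the second if $l=s-1$. The cones $W_l(1)$ cover all covectors.

Since $B$ is small, each branch takes the cone $W_l(1)$ of its forward class into the cone $W_l(3)$ of its backward class. The latter is separated from the complement of $W_l(4)$ by an angle $e^{-O(s)}$. Here, and in the next paragraph, the position within a disk is immaterial if $C_1$ is large. Indeed, moving within $D_i$ changes the surfaces along a segment by quasiconformal maps of dilatation $1+e^{O(s)}\rho$, so it changes Hodge norms and covectors by a relative amount $e^{O(s)}\rho$.

A fixed nonzero $\xi$ lies in $W_l(4)$ for at most $Ce^{2(s-l)+6\eps s}$ forward classes. To see this, take two such classes, with parameters $v,v'$, and define $\tau$ by $|v-v'|e^{2\tau}=1$. At time $\tau$ the two segments differ by $u_{\pm1}$, up to bounded lower triangular matrices. If $\tau\leq l-3\eps s$, then \eqref{eq: ratio} gives $R(\tau)\leq4e^{-\eps s}$ for both. This is impossible, since lower triangular matrices preserve the smallness of $R$, whereas $u_{\pm1}$ takes $(\xi_1,0)$ to $(\xi_1,\mp\xi_1)$. So $|v-v'|\leq e^{-2l+6\eps s}$, as required. By symmetry, a covector at $D_{i'}$ lies in $W_l(4)$ for at most $Ce^{2l+6\eps s}$ backward classes.

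For each forward class $\alpha$, partition the frequencies larger than $\Theta$ into subsets of the cones $W_l(1)$, and let $\Pi_{\alpha,l}$ be the corresponding Fourier projections. For each backward class $\alpha'$, let $\Pi'_{\alpha',l}$ be the projection to $W_l(4)$. Let $L_\Phi$ be the term of $L$ given by a branch with classes $\alpha,\alpha'$. In Fourier variables, the kernel of $(1-\Pi'_{\alpha',l})L_\Phi\Pi_{\alpha,l}$ is an oscillatory integral with phase $\xi\cdot a-\xi'\cdot\Phi(a)$. The gradient of this phase is at least $e^{-O(s)}(|\xi|+|\xi'|)$. Ten integrations by parts bound the Hilbert--Schmidt norm by $e^{O(s)}/\Theta$. For large $C_2$, the sum of all these error terms has norm at most one.

To estimate the remaining terms, pair them with $w\in L^2(\cT)$ and apply the Cauchy--Schwarz inequality over all branches and points. Holonomy preserves the transverse measure, so we get the bound
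\[
C\sum_l\Big(\sum_{i,\alpha}\|\Pi_{\alpha,l}u_i\|_2^2\Big)^{1/2}\Big(\sum_{i',\alpha'}\|\Pi'_{\alpha',l}w_{i'}\|_2^2\Big)^{1/2},
\]
where $u_i$ and $w_{i'}$ are the restrictions to the disks. By Plancherel's theorem and the two counts, this is at most $Cse^{(1+6\eps)s}\|u\|_2\|w\|_2$. This proves \eqref{eq: high}.

{\em Step 5: conclusion.} Let $u=f_j-f_j'$. By \eqref{eq: coupling}, its Fourier transform in the $i$th chart is at most $C|\xi|e^{-js/2}\int_{D_i}f_j$. Hence $\|u^{\rm low}\|_2\leq C\Theta^3e^{-js/2}\|f_j\|_2$, and the last term of \eqref{eq: high} is negligible if $j_0$ is large.

Put $I_j=\|f_j\|_2^2+\|f_j'\|_2^2$. The functions $Lf_j$ and $Lf_j'$ have disjoint supports, so \eqref{eq: transfer} and \eqref{eq: high} give
\[
I_{j+1}\leq Ce^{-4s}\|L(f_j-f_j')\|_2^2\leq e^{-(2-15\eps)s}I_j .
\]
Since $I_{j_0}$ is bounded, $I_N\leq Ce^{-(2-15\eps)(N-j_0)s}$.

On the other hand $f_N$ has integral at least $1/4$. By regularity it is supported on pairs with $d(\phi(X),\phi(X'))\leq2(\chi+\eps)Ns+C$. Lemma \ref{lem: count} and bounded overlap then give $I_N\geq ce^{-4(\chi+\eps)Ns}$. By Proposition \ref{prop: third} we have $4(\chi+\eps)<2-15\eps$, so the two bounds are incompatible when $N$, and then $s$, is large.
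\end{proof}

\begin{thebibliography}{MMW}

\bibitem[Ab]{Abr} D. Abramovich, {\em A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996).

\bibitem[AEM]{AEM} A. Avila, A. Eskin and M. M\"oller, {\em Symplectic and isometric $\SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

\bibitem[AG]{AG} A. Avila and S. Gou\"ezel, {\em Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, {\em Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem[BM]{BM} I. Bouw and M. M\"oller, {\em Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. 172 (2010).

\bibitem[EHK]{EHK} J. Ellenberg, C. Hall and E. Kowalski, {\em Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. 161 (2012).

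\bibitem[EFW]{EFW} A. Eskin, S. Filip and A. Wright, {\em The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EKZ]{EKZ} A. Eskin, M. Kontsevich and A. Zorich, {\em Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, {\em Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, {\em Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fi1]{Fi1} S. Filip, {\em Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).

\bibitem[Fi2]{Fi2} S. Filip, {\em Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).

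\bibitem[Fo]{Forni} G. Forni, {\em Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[GeJ]{GeJ} S. Gelbart and H. Jacquet, {\em A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).

\bibitem[GuJ]{GJ} E. Gutkin and C. Judge, {\em Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000).

\bibitem[JM1]{JM1} L. Jeffreys and C. Matheus, {\em Non-planarity of $\SL(2,\Z)$-orbits of origamis in $\cH(2)$}, arXiv:2107.08786.

\bibitem[JM2]{JM2} L. Jeffreys and C. Matheus, {\em Diameter bounds for $\SL(2,\Z)$-orbits of origamis in $\cH(2)$ and the Prym loci in $\cH(4)$ and $\cH(6)$}, arXiv:2502.10358.

\bibitem[JM3]{JM3} L. Jeffreys and C. Matheus, {\em Euler characteristics of $\SL(2,\Z)$-orbit graphs of origamis}, arXiv:2602.21984.

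\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, {\em Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[LN1]{LN1} E. Lanneau and D.-M. Nguyen, {\em Teichm\"uller curves generated by Weierstrass Prym eigenforms in genus 3 and genus 4}, J. Topol. 7 (2014).

\bibitem[LN2]{LN2} E. Lanneau and D.-M. Nguyen, {\em Weierstrass Prym eigenforms in genus four}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[Mag]{Magee} M. Magee, {\em On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials}, Compos. Math. 155 (2019).

\bibitem[MWS]{MWS} C. Matheus and G. Weitze-Schmith\"usen, {\em Explicit Teichm\"uller curves with complementary series}, Bull. Soc. Math. France 141 (2013).

\bibitem[Mat]{Mat} H. Matsumoto, {\em Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ec. Norm. Sup\'er. 2 (1969).

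\bibitem[Mc1]{McSpin} C. McMullen, {\em Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).

\bibitem[Mc2]{McPrym} C. McMullen, {\em Prym varieties and Teichm\"uller curves}, Duke Math. J. 133 (2006).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, {\em Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[MW]{MW} Y. Minsky and B. Weiss, {\em Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Mu]{Muk} R. Mukamel, {\em Orbifold points on Teichm\"uller curves and Jacobians with complex multiplication}, Geom. Topol. 18 (2014).

\bibitem[Oh]{Oh} H. Oh, {\em Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Se]{Sel} A. Selberg, {\em On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

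\bibitem[SW]{SW} J. Smillie and B. Weiss, {\em Finiteness results for flat surfaces: large cusps and short geodesics}, Comment. Math. Helv. 85 (2010).

\bibitem[So]{Solan} O. N. Solan, {\em Orbits in Teichm\"uller dynamics admits a critical exponent gap}, arXiv:2411.09144.

\bibitem[St]{St} R. Steinberg, {\em Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[Ta]{Tang} S. Tang, {\em Effective density of surfaces near Teichm\"uller curves}, arXiv:2411.03560.

\bibitem[YZ]{YZ} F. Yu and K. Zuo, {\em Weierstrass filtration on Teichm\"uller curves and Lyapunov exponents}, J. Mod. Dyn. 7 (2013).

\end{thebibliography}

\end{document}
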